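# Randomization Barely Helps in Online Sorting, TSP and Disk Packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online sorting, $n$ reals are written one by one into an array of $\gamma n$ cells, and the cost is the sum of the differences between consecutive entries. For constant $\gamma>1$, a deterministic algorithm with competitive ratio $O(\log^2 n)$ is known. The best published lower bound is $\Omega(\log n/\log\log n)$, and it needs an adaptive adversary. Aamand, Abrahamsen, Beretta and Kleist asked whether an oblivious adversary can match or exceed it.

We prove that every randomized algorithm has ratio $(\log n)^{2-o(1)}$ or more, which determines the exponent. The hard input is the sequence of leaves visited by a random walk on a binary tree. The result separates online sorting from list labeling, where randomization saves almost a full logarithmic factor.

For points in the plane the same input gives a sharper bound. It shows that the recent $O(\log^2 n)$-competitive algorithms for online TSP ordering with known optimum, online TSP scheduling, and online translational packing of unit disks in $\mathbb R^3$ are optimal up to $(\log\log n)^{O(1)}$ factors, even among randomized algorithms.

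## 1 Introduction

Anyone who shelves a growing collection of books without ever moving one has to guess where to leave gaps. Aamand, Abrahamsen, Beretta and Kleist [1] formalized this task as Online-Sorting$[\gamma,n]$ and showed that it governs the online packing of convex polygons by translation. They proved that a deterministic $\Delta$-competitive algorithm needs $\gamma\Delta=\Omega(\log n/\log\log n)$. Azar, Panigrahi and Vardi [6] later achieved ratio $O(\log^2 n)$ for every constant $\gamma>1$. Their technique now underlies $O(\log^2 n)$-competitive algorithms for several routing and packing problems [2, 7].

All these algorithms are deterministic, and the adversary of [1] inspects the array before it chooses each real. It was asked in [1] what an oblivious adversary can achieve. There was reason to expect randomization to help. In the closely related list labeling problem, deterministic algorithms need $\Omega(\log^2 n)$ moves per insertion [11], whereas randomized ones need only $\log n\cdot(\log\log n)^{O(1)}$ [9]. We show that online sorting admits no such improvement.

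**Theorem 1.** *There is a constant $C$ such that, for all sufficiently large $n$ and all $\gamma\ge1$, every randomized algorithm for* Online-Sorting$[\gamma,n]$ *has competitive ratio at least*
$$(\log n)^{\,2-C\sqrt{\log(2\gamma)/\log\log n}}.$$

Together with [6], this shows that the optimal randomized ratio is $(\log n)^{2-o(1)}$ for every constant $\gamma>1$, and more generally for $2\le\gamma\le(\log n)^{o(1)}$.

In TSP-Ordering, the reals are replaced by points in the plane. Here we lose less, and additional space is almost useless.

**Theorem 2.** *Every randomized algorithm for* TSP-Ordering$[\gamma,n]$ *in the Euclidean plane has competitive ratio*
$$\Omega\!\left(\frac{\log^2 n}{(\log\log n)^2\,\log^2(2\gamma)\,\log^2(\gamma\log n)}\right),$$
*even if it is told the optimal cost in advance.*

For constant $\gamma>1$, this is within a factor $O((\log\log n)^4)$ of the upper bound for known optimum in [2, 7]. It was asked in [7] whether a constant ratio is possible when the optimum is known, as it is on the line with $\gamma=\log^2 n$. Theorem 2 rules this out for all $\gamma\le 2^{(\log n)^{0.49}}$.

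Finally, we consider three problems for which Aamand et al. [2] gave deterministic $O(\log^2 n)$-competitive algorithms.

**Theorem 3.** *Every randomized algorithm has competitive ratio*

- *(a) $\Omega(\log^2 n/(\log\log n)^6)$ for* TSP-Scheduling *in the Euclidean plane;*
- *(b) $\Omega(\log^2 n/(\log\log n)^6)$ for* Disk-Packing *in $\mathbb R^3$;*
- *(c) $(\log n)^{\Omega(1)}$ for* Strip-Packing *of convex polygons.*

We do not determine the lower-order factors in these results. The exponent that we obtain in (c) is small, so the randomized exponent for polygons remains open.

### 1.1 Why random choices do not help

Nearby cells of a cheap array hold nearby values. As the array fills, each empty cell is therefore tied to smaller and smaller dyadic intervals. Our input follows a random walk on the tree of these intervals. Whenever the walker leaves the interval to which a cell is tied, it may never return, and the cell is then wasted. The algorithm's random bits have no influence on this risk.

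An algorithm with limited space must therefore fill many cells soon after tying them. We show that this forces the array to copy the walker's back-and-forth motion. That motion has length about $\log n$ on each of about $\log n$ scales.

### 1.2 Relation to previous work

**Online sorting.** For $\gamma=1$ the optimal ratio is $\Theta(\sqrt n)$ [1], also for randomized algorithms [3]. For constant $\gamma>1$, the subpolynomial upper bound of [1] was improved independently in [6] and [15]. We know of no published superconstant lower bound for randomized algorithms in this regime. Independent uniform reals can then be sorted with constant ratio [13], so the dependence between arrivals in our input is essential. The idea of making an algorithm waste cells near abandoned values comes from the "deserted space" of [1].

**Online TSP and packing.** TSP-Ordering was introduced in [3] and solved for $\gamma=1$ by Bertram [10]. A lower bound of $\Omega(\log n/\log\log n)$ for polylogarithmic $\gamma$ appears in [7]. It applies to deterministic algorithms that do not know the optimum. TSP-Scheduling was introduced in [2]. Its link to disk packing goes back to the offline work of Alt et al. [4].

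**List labeling and tools.** The $\log^2 n$ barrier for list labeling was first broken in [8]. We use the standard electrical description of random walks [12] and a Koch curve, as in Assouad's work on embeddings [5]. Adding up the excess length of a curve scale by scale is reminiscent of Jones's traveling salesman theorem [14].

### 1.3 Structure of the paper

Section 2 defines the problems, and Section 3 gives the reductions between them. Section 4 contains the main argument and proves Theorem 1. Sections 5 and 6 prove Theorems 2 and 3.

## 2 Terminology

We write $\log$ for the base-2 logarithm and assume that $n$ is sufficiently large. In each problem, $n$ items arrive one at a time and are handled irrevocably.

- Online-Sorting$[\gamma,n]$: each real in $[0,1]$ is put in an empty cell of an array with $\lfloor\gamma n\rfloor$ cells. The cost is the sum of the distances between consecutive entries, with $0$ prepended and $1$ appended. The optimum is $1$.
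- TSP-Ordering$[\gamma,n]$: the same problem for points in the plane, without the two extra entries. The optimum is the length of a shortest path through the points.
- TSP-Scheduling: each point $y_i$ gets a time $p_i\ge0$, subject to $|p_i-p_j|\ge|y_i-y_j|$ for all $j$. The cost is $\max_i p_i$, and the optimum is again the length of a shortest path.
- Disk-Packing: pairwise non-parallel unit disks in $\mathbb R^3$ are translated so that their relative interiors are disjoint. The cost is the volume of their axis-parallel bounding box.
- Strip-Packing: convex polygons are translated into $[0,\infty)\times[0,1]$ with disjoint interiors. The cost is the occupied width.

A randomized algorithm is *$\Delta$-competitive* if its expected cost on every fixed input is at most $\Delta\cdot\mathrm{OPT}$. For a random input, we can then fix the algorithm's random bits so that the expected cost is at most $\Delta\cdot\mathbb E[\mathrm{OPT}]$.

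For a metric $d$, the *$d$-length* of an array is the sum of the distances between consecutive entries. Deleting entries does not increase it. On $[0,1]$ we use the metrics $d_\eta(x,y)=|x-y|^{1-\eta}$ for $0\le\eta\le1/2$.

## 3 The connection between sorting, scheduling and packing

The first reduction is proved in Section 3 of [1].

**Lemma 4 ([1]).** *Reals $x_1,\dots,x_n\in[0,1]$ can be converted online into parallelograms that fit in a strip of width $2$. An online packing of these parallelograms of width $w$ yields an online placement of the reals, within the first $nw+1$ cells, of $d_0$-length at most $2w$.*

**Lemma 5.** *Distinct points in a fixed disk of radius $1$ can be converted online into non-parallel unit disks in $\mathbb R^3$ with the following properties. If the shortest path through the points has length $T$, the disks fit in volume $8T+8$. An online packing of volume $V$ yields an online schedule of cost $O(V)$.*

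*Proof.* Translate the points so that $|y-(2,0)|\le1$. Represent $y$ by the unit disk centered at the origin in the plane $\{(x,\langle y,x\rangle):x\in\mathbb R^2\}$.

Offline, we follow [4] and stack the centers on the vertical axis in the order of a shortest path. Consecutive heights differ by twice the distance between the corresponding points. The disks are then disjoint and fit in a $2\times2\times(2T+2)$ box.

Now consider an online packing. Since $1\le|y|\le3$, each disk has height at least $1$, and its vertical projection contains a concentric disk of radius $0.3$. The bounding box therefore meets $O(V)$ cubes of a grid with side $0.1$. Number these cubes $1,2,\dots$ in the order in which they first receive a center.

Suppose that the disk of $y$ has its center in cube $r$. Let $p$ be the height at which its plane meets the vertical line through the center of the cube, measured from that center. Then $|p|<0.3$, and we give $y$ the time $5r+5p$.

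Times from different cubes differ by at least $2$, which bounds all distances. Two disks from the same cube both lie over the disk of radius $0.2$ around the vertical line. Their planes do not cross there, so $|p-p'|\ge0.2|y-y'|$. The schedule is thus feasible. ∎

**Lemma 6.** *Let $Y$ be a set of at most $n^{1/4}+1$ points in the plane with pairwise distances at least $n^{-1/4}/16$. A stream of $n$ points from $Y$ can be converted online into $n$ distinct points, each moved by at most $2n^{-1/2}$, so that the shortest path grows by at most $2$. An online schedule of cost $w$ for the new points yields an online placement of the old points, within the first $nw+1$ cells, of length at most $2w$.*

*Proof.* For each $y\in Y$, take a $\lceil\sqrt n\rceil\times\lceil\sqrt n\rceil$ grid of spacing $1/n$ with a corner at $y$. Replace successive copies of $y$ by successive points along a snake path through this grid, starting at $y$. Following the used parts of the snakes and returning to their corners adds at most $1+2|Y|n^{-1/2}\le2$ to a path.

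The distance between two new points is at least $1/n$, and at least half the distance between the corresponding old points. We can therefore put the point scheduled at time $p$ in cell $\lfloor np\rfloor$, counting from $0$. No collisions occur, and the length is at most $2w$. ∎

## 4 Online sorting

### 4.1 The random stream

Let $L=\lfloor(\log n)/4\rfloor$. For an integer parameter $2\le\ell\le L$, put
$$P=L/\ell,\qquad \lambda=2^{1/\ell},\qquad\theta=1-1/\lambda .$$
Then $1/(2\ell)\le\theta\le\lambda-1\le1/\ell$.

The dyadic subintervals of $[0,1]$ of length $2^{-j}$ are the *nodes of level $j$*, for $0\le j\le L$. They form a binary tree. We give the root a parent, called the *exit*. The edge above a node of level $j$ has resistance $\rho_j$, where
$$\rho_0=1,\qquad\rho_j=\theta\lambda^j\quad(j\ge1),\qquad\text{so that}\qquad\rho_0+\dots+\rho_j=\lambda^j .$$
A *walker* starts at the root and stops on reaching the exit. In each step it chooses an incident edge with probability inversely proportional to its resistance. An *excursion of level $j$* lasts from a step down into a node of level $j$ until the step back up to that node's parent.

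We use two standard facts. The first is the gambler's ruin formula. Suppose that the walker is on the path from a vertex $u$ to a descendant $v$, at resistances $r_u$ and $r_v$ from them. Then
$$\Pr[\text{it reaches }u\text{ before }v]=\frac{r_v}{r_u+r_v}.\tag{1}$$

The second is that excursions form a branching process. During an excursion of level $1\le j<L$, the number of steps into a given child is geometric with mean $1/\lambda$. The total for both children is geometric with mean $2/\lambda$. At the root, these means are $1/\rho_1$ and $2/\rho_1$. Hence a node of level $j\ge1$ is entered from above $1/\rho_j$ times in expectation, and the expected number of leaf visits is $\nu=2^L/\rho_L$. Put
$$q=\lfloor n/(40\nu)\rfloor,\qquad \mu=q\nu\in[n/80,\,n/40].$$

A leaf is *safe* if, for every $1\le j\le L$, its midpoint is at distance at least $2^{-j}/(100L)$ from the endpoints of its ancestor of level $j$. Each $j$ excludes at most a fraction $4/(100L)$ of the leaves, so more than $90\%$ of the leaves are safe.

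**Each visit to a safe leaf produces $q$ copies of its midpoint.** Let $N$ be the number of reals produced. The *stream* consists of the first $\min\{N,\lfloor n/2\rfloor\}$ of them.

**Lemma 7.**

- *(a) $\Pr[n/320\le N\le n/2]\ge0.09$.*
- *(b) Consider an excursion into a node of level $i\ge1$, and a descendant $w$ of level $i+h$, where $1\le h\le\ell$. Let $D(w)$ be the number of visits to leaves of $w$ during the excursion, divided by its mean. Then $\mathbb E[D(w)^2]\le20h$.*

*Proof.* For a branching process with $Z_0=1$ and geometric offspring of means $m_1,m_2,\dots$, the usual variance recursion gives
$$\operatorname{Var}\!\left(\frac{Z_t}{\mathbb EZ_t}\right)=\sum_{s=1}^t\frac{1+1/m_s}{\mathbb EZ_{s-1}}.$$
Note that $\lambda<3/2$. In (b), the first $h$ generations have mean $1/\lambda$ and contribute at most $5$ each, since $\lambda^h\le2$. The later generations have mean $2/\lambda$ and contribute at most $14$ in total. Thus $\mathbb E[D(w)^2]\le5h+15\le20h$.

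For (a), let $Z$ count all leaf visits and $Z'$ the visits to safe leaves. Here $m_1\ge4$, and the formula gives $\mathbb E[Z^2]\le4\nu^2$. Therefore $\Pr[Z>20\nu]\le0.01$. Since $\mathbb E[Z']\ge0.9\nu$, the Paley–Zygmund inequality gives $\Pr[Z'\ge\nu/4]\ge0.65^2/4>0.1$. Finally, $N=qZ'$. ∎

### 4.2 The main bound

We say that a deterministic online algorithm *achieves* $(\gamma,W,\eta)$ if, with probability at least $0.95$, it places the whole stream in an array of $\lfloor\gamma n\rfloor$ cells with $d_\eta$-length at most $W$. In the remaining cases it may give up.

**Proposition 8.** *There are absolute constants $c_0,C_0>0$ with the following property. Let $\gamma\ge1$, $0<\varepsilon\le1/4$ and $\eta\in\{0,1/\ell\}$. Put $\Lambda=2^P$ if $\eta=0$, and $\Lambda=1$ otherwise. Let $H=\log(\gamma\Lambda L)$, and suppose that*
$$C_0\log(2\gamma)/\varepsilon\;\le\;P\;\le\;c_0L^{1-4\varepsilon}/H .$$
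*If an algorithm achieves $(\gamma,W,\eta)$, then*
$$W=\Omega\!\left(\frac{L^{2-6\varepsilon}}{\Lambda PH^2}\right).$$

Fix such an algorithm. We may assume $W\le L^2$. Let $S$ be the event that the algorithm succeeds and $n/320\le N\le n/2$. By Lemma 7, $\Pr[S]\ge0.04$.

Put $s_j=2^{\eta j}$, and note that $\lambda^j/s_j\le\Lambda$ for $j\le L$. For $1\le j\le L$, let $M_j$ be the largest power of two not exceeding $ns_j2^{-j}/L^6$. Cut the array into consecutive *segments of level $j$* with $M_j$ cells each, except that the last may be shorter. The $M_j$ are non-increasing positive integers, so these partitions are nested.

A segment of level $j$ is *mixed* if it contains reals from two different nodes of level $j$. A placed real is *good* if none of its $L$ segments is mixed in the final array.

A mixed segment of level $j$ contains two consecutive entries from different nodes. As the leaves are safe, their $d_\eta$-distance is at least $s_j2^{-j}/(100L)$. On $S$, the mixed segments of all levels therefore contain at most $100L^2Wn/L^6\le n/640$ cells. Hence
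$$\text{on }S\text{, at least }n/640\text{ reals are good.}\tag{2}$$

A level $i$ is *prompt* for a good real if this real arrives during the same excursion of level $i$ as the first real placed in its segment of level $i$. Let $\Pi$ be the number of pairs consisting of a good real and a level $1\le i\le L-\ell+1$ that is prompt for it. We first show that limited space makes $\Pi$ large, and then that small length makes $\Pi$ small.

### 4.3 Limited space forces many prompt levels

**Lemma 9.** *There is an absolute constant $0<c_1<1$ such that $\mathbb E[\mathbf 1_S\Pi]\ge c_1nL^{1-\varepsilon}$.*

The idea is to follow one cell. Each time the walker leaves the node to which the cell is tied, some levels cease to be prompt. The same departure also carries a fixed risk that the cell is never filled, and a supermartingale compares these two effects. Auxiliary coins, used only in the analysis, then convert a few surviving levels into many.

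*Proof.* Choose a uniformly random cell. Let $G$ be the event that $S$ holds and the cell contains a good real. By (2), $\Pr[G]\ge1/(16000\gamma)$.

**Following the cell.** We follow the cell until it is filled or one of its segments becomes mixed. It starts at level $0$. It *advances to level $j$* when its segment of level $j$ receives a first real, and we let $u_j$ be the node of level $j$ containing that real. Simultaneous advances are processed in increasing order of level. While we follow the cell, the nodes $u_1,u_2,\dots$ form a downward path.

An *absence* begins when the cell is at a level $j\ge1$ and the walker steps from $u_j$ to its parent. It ends when the walker *returns* to $u_j$ or reaches the exit. During an absence, the cell cannot advance or be filled unless one of its segments becomes mixed. On $G$, the cell therefore reaches level $L$, and every absence ends with a return.

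Let $K$ be the number of nodes among $u_j,\dots,u_1$ that the walker leaves upwards during an absence. Condition on the past at the start of the absence. By (1), the walker fails to return with probability $\rho_j/\lambda^j=\theta$. For $1\le t\le j$, the event $K\ge t$ has probability $\theta/(1-\lambda^{-t})$, and it includes the event of not returning. Thus
$$\Pr[\text{return}]=\frac1\lambda,\qquad\Pr[K\ge t\mid\text{return}]\le\frac{\lambda-1}{2^{t/\ell}-1}\quad(t\ge1).\tag{3}$$
On $G$, level $i$ can fail to be prompt only if some absence at a level $j\ge i$ has $K\ge j-i+1$.

**Storing levels.** We maintain a set of *stored* levels and at most one *candidate* level. When the cell is at level $j$, the *age* of a level $i\le j$ is $j-i+1$. Let $a$ be the age of the candidate, with $a=0$ if there is none.

For every $i$ and every $1\le a<\ell$, prepare an independent coin $(i,a)$ that shows heads with probability $(1-\varepsilon)/a$. We apply two rules.

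- When the cell advances to level $j$, make $j$ the candidate if there is none. Let $i$ be the candidate. If its age $a$ equals $\ell$, store it, so that it ceases to be the candidate. Otherwise, discard it if coin $(i,a)$ shows heads.
- After an absence that ends with a return, discard every stored or candidate level of age at most $K$.

Consider the potential $\Psi=a+\ell\cdot(\text{number of stored levels})$. Each advance increases it by $1$ before a coin is inspected. Let $B_{\rm coin}$ and $B_{\rm walk}$ be its total decreases due to coins and absences, respectively. On $G$, the final number $R$ of stored levels satisfies
$$\ell R\ge L-\ell-B_{\rm coin}-B_{\rm walk}.\tag{4}$$

Condition on the walk and the cell. Each advance inspects at most one fresh coin, which decreases $\Psi$ by $a$ with probability $(1-\varepsilon)/a$. Hence $\mathbb E[B_{\rm coin}\mid G]\le(1-\varepsilon)L$.

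**Losses from absences.** Now condition on the cell and the coins instead. The ages of stored levels are at least $\ell$ and differ from each other by at least $\ell$. An absence therefore decreases $\Psi$ by an amount
$$b\le a\,\mathbf 1[K\ge a]+\ell\lfloor K/\ell\rfloor,\qquad a<\ell .$$
Let $\kappa=1/10$. By (3), conditionally on the past,
$$\mathbb E\big[e^{\kappa b/\ell}-1\mid\text{return}\big]\le(\lambda-1)\left(\frac{e^{\kappa a/\ell}-1}{2^{a/\ell}-1}+\sum_{r\ge1}\frac{e^{\kappa(r+1)}-1}{2^r-1}\right)\le\lambda-1 .$$
Here the first fraction is at most $\kappa/\ln2<0.15$ and is omitted if $a=0$. The series is less than $0.6$.

It follows that $\mathbb E[\mathbf 1_{\rm return}\,e^{\kappa b/\ell}]\le1$. The product of these factors over successive absences is a nonnegative supermartingale, so $\mathbb E[\mathbf 1_Ge^{\kappa B_{\rm walk}/\ell}]\le1$. By Jensen's inequality,
$$\mathbb E[B_{\rm walk}/\ell\mid G]\le10\ln(16000\gamma).$$
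Substituting in (4) and taking $C_0$ large enough, we obtain
$$\mathbb E[R\mid G]\ge\varepsilon P-1-10\ln(16000\gamma)\ge\varepsilon P/2 .$$

**Counting prompt levels.** On $G$, a level $i$ that is stored at the end is prompt and satisfies $i\le L-\ell+1$. Moreover, all coins $(i,1),\dots,(i,\ell-1)$ show tails. This last event is independent of the walk and the cell, and has probability
$$\pi=\prod_{a=1}^{\ell-1}\Big(1-\frac{1-\varepsilon}a\Big)=\frac{\varepsilon}{\ell-1}\prod_{a=2}^{\ell-1}\Big(1+\frac{\varepsilon}{a-1}\Big)\le6\varepsilon\ell^{\varepsilon-1}.$$
Given $G$, the expected number of prompt levels $i\le L-\ell+1$ is therefore at least
$$\frac{\varepsilon P}{2\pi}\ge\frac{L\ell^{-\varepsilon}}{12}\ge\frac{L^{1-\varepsilon}}{12}.$$
By (2), the expected number of good reals on $S$, namely $\lfloor\gamma n\rfloor\Pr[G]$, is at least $n/16000$. The lemma follows. ∎

### 4.4 Prompt levels are expensive

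Put $\delta=c_1L^{-\varepsilon}/21$. Let $h$ be the least integer with $2^h/h\ge6\gamma\Lambda L^6/\delta^3$, and put
$$k=\lceil h/\delta^3\rceil,\qquad A=h/\delta,\qquad b_i=n\lambda^i/\ell,\qquad z_0=\frac{\delta^2\ell}{3hn\Lambda}.$$
Then $h=O(H)$ and $k=O(HL^{3\varepsilon})$. If $c_0$ is small enough, the upper bound on $P$ gives
$$30kP\le c_1L^{1-\varepsilon}/3,\qquad\text{and in particular}\qquad h\le k<\ell.\tag{5}$$

A single excursion visits only a small part of its node, and it does not produce too many reals in any one place. We make this precise first.

Let $\beta$ be an excursion of level $1\le i\le L-k$. Let $U_\beta$ be the union of the nodes of level $i+k$ that it visits. Consider a real produced during $\beta$, and let $w$ be its node of level $i+h$. The real is *$i$-typical* if

- (T1) $\beta$ produces at most $Ab_i|w|$ reals in $w$, and
- (T2) every interval $I$ that meets $w$ and has $|I|\ge|w|$ satisfies $|I\cap U_\beta|\le\delta|I|$.

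**Lemma 10.** *For each $i$, the expected number of reals that are not $i$-typical is at most $\delta n$.*

*Proof.* Consider one excursion $\beta$ into a node $v$ of level $i$. It produces at most $\mu\rho_i|w|D(w)$ reals in $w$. Since $\mu\rho_i\le b_i$, condition (T1) can fail only if $D(w)>A$. By Lemma 7,
$$\mathbb E\big[D(w)\mathbf 1[D(w)>A]\big]\le20h/A=20\delta .$$

By (1), $\beta$ visits a given descendant of level $i+k$ with probability $\rho_i/(\rho_i+\dots+\rho_{i+k})\le1/k$. Hence $\mathbb E|U_\beta|\le|v|/k$.

For each descendant $w$ of $v$ that violates (T2), choose a witnessing interval. Select disjoint witnesses greedily, in order of decreasing length. Their fivefold dilations cover all violating nodes, so these nodes have total length at most $5|U_\beta|/\delta$.

A uniformly random descendant $w$ of level $i+h$ thus violates (T2) with probability at most $5/(k\delta)$. By the Cauchy–Schwarz inequality,
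$$\mathbb E\big[D(w)\mathbf 1[w\text{ violates (T2)}]\big]\le\sqrt{100h/(k\delta)}\le10\delta .$$
So $\beta$ produces at most $30\delta\mu\rho_i2^{-i}$ atypical reals in expectation. The expected number of excursions of level $i$ is $2^i/\rho_i$. By the strong Markov property, the expected total is at most $30\delta\mu\le\delta n$. ∎

The rest of the argument is deterministic. Fix an outcome in $S$, and consider only segments that contain a good real. Such segments are not mixed. For a segment $\sigma$ of level $j$, let $g(\sigma)$ be the number of its good reals and $I(\sigma)$ their convex hull. Define its *spread* as
$$z(\sigma)=s_j|I(\sigma)|/g(\sigma).$$

The *children* of a segment $\sigma$ of level $i\le L-k$ are the segments $\sigma'\subseteq\sigma$ of level $i+k$. Their *overlap* is
$$X(\sigma)=\sum_{\sigma'}|I(\sigma')|-\Big|\bigcup_{\sigma'}I(\sigma')\Big| .$$
A good real in a child $\sigma'$ *drops at level $i$* if $z(\sigma)\ge z_0$ and $z(\sigma')\le z(\sigma)/2$.

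**Lemma 11.** *Fix $1\le r\le k$, and let $i$ range over the levels $r,r+k,r+2k,\dots$ that are at most $L-k$. Then*
$$\sum_{\sigma\text{ of level }r}s_r|I(\sigma)|+\sum_i\sum_{\sigma\text{ of level }i}s_{i+k}X(\sigma)\le W.\tag{6}$$
*The total number of drops at these levels is at most $30(2W/z_0+nP)$.*

*Proof.* Delete all reals that are not good from the array. Fix $y\in[0,1]$ that is not the midpoint of a leaf. The segments of levels $r,r+k,\dots$ with $y\in I(\sigma)$ form a forest under the child relation.

A leaf of this forest, of level $j$, contains two consecutive entries $x,x'$ on opposite sides of $y$. They lie in one node of level $j$, so $|x-x'|^{-\eta}\ge s_j$. Different leaves give different pairs.

Partition the forest into downward paths by continuing from each internal vertex to one of its children. Give weight $s_j$ to a path that starts at level $j$. Each path ends in its own leaf, so the total weight is at most the sum of $|x-x'|^{-\eta}$ over all consecutive pairs on opposite sides of $y$.

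One path starts at each root, and all but one of the children of each internal vertex start a path. The integral of the total weight over $y$ is therefore the left side of (6). The integral of the upper bound is $\sum|x-x'|^{1-\eta}\le W$. This proves (6).

Next, for a good real in a child $\sigma'$ of a segment $\sigma$ of level $i$, let
$$t=\frac{z(\sigma')+z_0}{z(\sigma)+z_0}.$$
We always have $t-1-\ln t\ge0$. For a drop we have $t\le3/4$, and hence $t-1-\ln t\ge1/30$. It remains to bound the sums of $t-1$ and of $-\ln t$.

Summing over the good reals of $\sigma$ gives
$$\sum(t-1)=\frac{s_{i+k}\sum_{\sigma'}|I(\sigma')|-s_i|I(\sigma)|}{z(\sigma)+z_0}\le\frac{s_{i+k}X(\sigma)}{z_0}+\frac k\ell\,g(\sigma),$$
where we used $s_{i+k}/s_i\le2^{k/\ell}\le1+k/\ell$. There are at most $L/k$ values of $i$. By (6), the total over all $i$ and $\sigma$ is at most $W/z_0+nP$.

For a fixed real, the sum of $-\ln t$ over $i$ telescopes. It is at most $\ln(1+z(\sigma)/z_0)\le z(\sigma)/z_0$, where $\sigma$ is the real's segment of level $r$. By (6), the total over all good reals is at most $W/z_0$. ∎

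**Lemma 12.** $\ \mathbb E[\mathbf 1_S\Pi]\le7\delta nL+30knP+64kW/z_0$.

*Proof.* Fix an outcome in $S$, a level $i\le L-k$, and a segment $\sigma$ of level $i$. Write $I=I(\sigma)$. All good reals of $\sigma$ for which $i$ is prompt come from a single excursion $\beta$. Let $p(\sigma)$ count those that are $i$-typical and do not drop at level $i$. We distinguish three cases.

*Case 1: $g(\sigma)<\delta M_i/\gamma$.* There are at most $2\gamma n/M_i$ segments of level $i$. The segments in this case thus contribute at most $2\delta n$ in total.

In the other cases $g(\sigma)\ge\delta M_i/\gamma$. Since $M_i\ge ns_i2^{-i}/(2L^6)$, the choice of $h$ gives
$$3Ab_i2^{-i-h}\le\delta g(\sigma).\tag{7}$$

*Case 2: $3Ab_i|I|\le\delta g(\sigma)$.* The nodes of level $i+h$ that meet $I$ have total length at most $|I|+2\cdot2^{-i-h}$. By (T1) and (7), $p(\sigma)\le\delta g(\sigma)$.

*Case 3: $3Ab_i|I|>\delta g(\sigma)$.* Then $|I|>2^{-i-h}$ by (7), and $z(\sigma)>s_i\delta/(3Ab_i)\ge z_0$. We may assume $p(\sigma)>0$, so (T2) gives $|I\cap U_\beta|\le\delta|I|$.

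Consider the children $\sigma'$ that contain a real counted by $p(\sigma)$. None of them is mixed, so each has $I(\sigma')\subseteq I\cap U_\beta$. The sum of their lengths $|I(\sigma')|$ is therefore at most $\delta|I|+X(\sigma)$. Their reals do not drop, so $z(\sigma')>z(\sigma)/2$. Since $s_{i+k}\le2s_i$, this gives $g(\sigma')\le4s_i|I(\sigma')|/z(\sigma)$. Consequently,
$$p(\sigma)\le4\delta g(\sigma)+4s_iX(\sigma)/z_0 .$$

Together, the three cases give
$$\sum_\sigma p(\sigma)\le6\delta n+\frac4{z_0}\sum_\sigma s_iX(\sigma).$$
Sum over $i$, noting that $L-\ell+1\le L-k$. Apply Lemma 11 for each of the $k$ values of $r$ to bound the overlaps and the drops. Finally, take expectations and use Lemma 10 for the atypical reals. ∎

### 4.5 Combining the bounds

*Proof of Proposition 8.* By the choice of $\delta$ and by (5), each of the first two terms in Lemma 12 is at most $c_1nL^{1-\varepsilon}/3$. Comparing with Lemma 9 gives
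$$W\ge\frac{c_1nL^{1-\varepsilon}z_0}{192k}=\Omega\!\left(\frac{L^{1-\varepsilon}\delta^5\ell}{\Lambda h^2}\right)=\Omega\!\left(\frac{L^{2-6\varepsilon}}{\Lambda PH^2}\right).\qquad∎$$

**Corollary 13.** *Suppose that $2\gamma\le L^{1/64}$, and let $\varepsilon=\sqrt{\log(2\gamma)/\log L}$. There is a choice of $\ell$ for which achieving $(\gamma,W,0)$ requires $W\ge L^{2-O(\varepsilon)}$.*

*Proof.* We have $\varepsilon\le1/8$. Take $\ell=\lfloor L/(C_0\varepsilon\log L)\rfloor$. Then
$$C_0\log(2\gamma)/\varepsilon=C_0\varepsilon\log L\le P\le2C_0\varepsilon\log L .$$
Hence $\Lambda\le L^{2C_0\varepsilon}$ and $H=O(\log L)$, so Proposition 8 applies. Since $L^\varepsilon\ge2^{\sqrt{\log L}}$, constants and powers of $\log L$ are absorbed in $L^{O(\varepsilon)}$. ∎

*Proof of Theorem 1.* If $2\gamma>L^{1/64}$, the claimed bound is at most $1$ for large $C$. Otherwise, take the stream of Corollary 13 and pad it with zeros to length $n$.

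Fix the random bits of a $\Delta$-competitive algorithm so that its expected cost is at most $\Delta$. By Markov's inequality, it achieves $(\gamma,20\Delta,0)$. Corollary 13 and $L=\Theta(\log n)$ give the theorem. ∎

## 5 Online TSP

On the line we lose the factor $\Lambda=2^P$, because the walker visits only a $2^{-P}$ fraction of the leaves in expectation. The metric $d_{1/\ell}$ magnifies the leaves by exactly this factor. We show that this leaves the optimum small and that the metric can be realized in the plane. Throughout this section, $\eta=1/\ell$.

**Lemma 14.** *The sorted path through $0$ and the reals of the stream has expected $d_\eta$-length at most $P+2$.*

*Proof.* Partition $[0,1]$ into the maximal unvisited nodes and the halves of the visited leaves. By subadditivity, the length of the path is at most the sum of $|J|^{1-\eta}$ over the parts $J$.

By (1), a node of level $j$ is visited with probability $\lambda^{-j}$. For $j\ge1$, it is thus a maximal unvisited node with probability $(\lambda-1)\lambda^{-j}$. Its $d_\eta$-diameter is $2^{-j}\lambda^j$. In expectation, each level contributes $\lambda-1\le1/\ell$, and the visited leaves contribute at most $2$. ∎

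The next construction is classical. We include a proof because we need constants independent of $\eta$.

**Lemma 15.** *For sufficiently large $\ell$, there is a map $f$ from $[0,1]$ into a disk of radius $1/2$ such that*
$$d_\eta(x,y)/8\le|f(x)-f(y)|\le4\,d_\eta(x,y).$$

*Proof.* Define $\alpha$ by $\cos\alpha=2^{-\eta}$, and assume $13\alpha\le\pi/3$. Start with a segment of length $1$. In step $j$, replace every edge by the legs of an isosceles triangle erected on it with base angle $\alpha$. Erect all triangles on the left if $j$ is odd, and on the right if $j$ is even.

After step $j$, the edges have length $r_j=2^{-j(1-\eta)}$. Each triangle contains the two triangles erected on its legs. The limit curve $f$ therefore maps each dyadic interval of length $2^{-j}$ into the triangle on the corresponding edge.

A new vertex has turning angle $\pm2\alpha$, and later steps change this angle by $2\alpha$ with alternating signs. All turning angles thus have absolute value at most $4\alpha$.

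For $x<y$, let $j$ be the least level at which their dyadic intervals are neither equal nor adjacent. The points lie within four consecutive intervals, with a whole interval between them. Hence $2^{-j}\le y-x\le4\cdot2^{-j}$ and $|f(x)-f(y)|\le4r_j$.

The bases and legs of the four corresponding triangles make angles at most $13\alpha$ with the first base. Projecting onto that direction, each triangle has the same image as its base, and these images appear in order. Each has length at least $r_j/2$, so $|f(x)-f(y)|\ge r_j/2$. ∎

*Proof of Theorem 2.* Put $\varepsilon=1/\log L$, $H=\log(\gamma L)$ and $P_0=C_0\log L\cdot\log(2\gamma)$. The claim is that $\Delta=\Omega(L^2/(P_0H)^2)$, which is trivial if $P_0H>c_0L/32$.

Otherwise, take $\ell=\lfloor L/P_0\rfloor$. Then $\ell$ is large and $P_0\le P\le2P_0$. Since $L^\varepsilon=2$ and $\Lambda=1$, Proposition 8 shows that
$$\text{achieving }(\gamma,W,\eta)\text{ requires }W=\Omega\big(L^2/(PH^2)\big).\tag{8}$$

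Announce that the optimum is $T=400(P+2)$, and present the images under $f$ of the reals in the stream. Stop early if the next point would make the shortest path through the presented points and $f(0)$ longer than $T$. By Lemmas 14 and 15, this happens with probability at most $0.01$.

Pad the input to $n-1$ points with copies of $f(0)$. Choose the last point so that the optimum is exactly $T$, which is possible by continuity.

Fix the random bits of a $\Delta$-competitive algorithm so that its expected cost is at most $\Delta T$. With probability at least $0.95$, we do not stop early and its cost is at most $25\Delta T$. By Lemma 15, it achieves $(\gamma,200\Delta T,\eta)$. Now (8) gives $\Delta=\Omega(L^2/(PH)^2)$. ∎

## 6 Online scheduling and packing

*Proof of Theorem 3.* **(a)** Suppose that an algorithm is $\Delta$-competitive with $\Delta\le L^2$. Take $\gamma=L^4$, and choose $\ell$ and $\eta$ as in the proof of Theorem 2. Then $P=\Theta(\log^2L)$ and $H=\Theta(\log L)$.

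Pad the stream with zeros to length $n$ and apply $f$. There are at most $2^L+1$ possible points, at pairwise distances at least $2^{-L-4}$, so Lemma 6 applies. By Lemmas 14 and 15, the resulting input has expected optimum $O(P)$.

After the random bits are fixed, the schedule has cost at most some $w=O(\Delta P)$ with probability at least $0.95$. We have $w+1\le\gamma$. Lemmas 6 and 15 now give an algorithm that achieves $(\gamma,16w,\eta)$. By (8),
$$\Delta=\Omega\big(L^2/(PH)^2\big)=\Omega\big(L^2/\log^6L\big).$$

**(b)** The points used in (a) are distinct and lie in a fixed disk of radius $1$. By Lemma 5, a $\Delta$-competitive packing algorithm yields a schedule for them with expected cost $O(\Delta P)$. This is the only property of the scheduling algorithm used in (a), so the same bound follows.

**(c)** Let $\gamma=L^c$, where $c>0$ is a constant small enough that Corollary 13 applies and gives $W\ge L$. Suppose that a packing algorithm is $\Delta$-competitive with $\Delta\le\gamma/41$.

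Pad the stream of Corollary 13 with zeros and apply Lemma 4. After the random bits are fixed, the width is at most $40\Delta$ with probability at least $0.95$. We obtain an algorithm that achieves $(\gamma,80\Delta,0)$. Since $80\Delta<L$, this is a contradiction. Hence $\Delta>L^c/41$. ∎
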